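\documentclass[12pt]{article}
\usepackage{mathptmx}
\usepackage[a4paper]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title{Vorticity at the singular times of \\ the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the vorticity equation whose drift $u$ is an arbitrary suitable weak solution of the three-dimensional Navier-Stokes equations. We prove that if $u$ has a singular point at time $T$, then the vorticity at the same time $T$ is non-zero almost everywhere. The result is local, and no scale-invariant bound is assumed. It yields two-sided estimates, $|u|\asymp r^{-1}$ and $|\nabla\times u|\asymp r^{-2}$ on most of the ball of radius $r$ about a singular point, with constants depending only on the size of the solution at the one scale $r$. It follows that a Leray-Hopf solution in $L_{t}^{\infty}(\mathrm{BMO}_{x}^{-1})$ is regular at every time at which it belongs to $\mathrm{VMO}^{-1}$, and that a Leray-Hopf solution in $L_{t}^{\infty}(\dot{B}_{\infty,q}^{-1})$ with $q<\infty$ is smooth. This is the endpoint $p=\infty$ of the theorems of Escauriaza, Seregin and \v{S}ver\'ak and of Gallagher, Koch and Planchon. We also obtain a logarithmic blow-up rate for critical norms at Type I singularities, and show that a non-zero periodic suitable weak solution cannot come to rest in finite time.
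\end{abstract}

\section{Introduction}

An incompressible fluid in $\R^{3}$ with unit viscosity and no external force is governed by the Navier-Stokes equations
\begin{equation}
\frac{\partial}{\partial t}u+u\cdot\nabla u=\Delta u-\nabla p,\qquad\nabla\cdot u=0.\label{eq:ns}
\end{equation}
J. Leray \cite{Leray} constructed global weak solutions with $u\in L_{t}^{\infty}L_{x}^{2}$ and $\nabla u\in L_{t}^{2}L_{x}^{2}$. L. Caffarelli, R. Kohn and L. Nirenberg \cite{CKN} showed that the singular set of a weak solution which satisfies the local energy inequality has one-dimensional measure zero. In terms of the parabolic operator
\begin{equation}
L=\frac{\partial}{\partial t}-\Delta+u\cdot\nabla,\label{eq:L}
\end{equation}
the velocity and the vorticity $\omega=\nabla\times u$ satisfy
\begin{equation}
Lu=-\nabla p,\qquad L\omega=\omega\cdot\nabla u.\label{eq:vort}
\end{equation}

With these two equations in mind, Z. Qian and G. Xi \cite{QX} proved that the fundamental solution of $L$ obeys Aronson's two-sided Gaussian estimate when the divergence-free drift $u$ lies in $L_{t}^{\infty}(\mathrm{BMO}_{x}^{-1})$. The Harnack inequality in this class is due to G. Seregin, L. Silvestre, V. \v{S}ver\'ak and A. Zlato\v{s} \cite{SSSZ}. The lower Gaussian bound expresses the fact that such a drift cannot confine heat: a source at one point is felt everywhere at once.

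There are two obstacles to drawing the same conclusion for the vorticity of a weak solution. Firstly, the energy class is supercritical, and for supercritical drifts the Gaussian bounds are false in general (see \cite{Wu,AD}). Secondly, $\omega$ has no sign. The vorticity sent out by a singularity could conceivably cancel exactly, and a flow could then become singular and come to rest at the same instant. Excluding this cancellation is the decisive step in the theorem of L. Escauriaza, G. Seregin and V. \v{S}ver\'ak \cite{ESS} that solutions in $L_{t}^{\infty}L_{x}^{3}$ are smooth. Their argument starts from spatial infinity, where the solution has to be bounded. It does not reach the class $L_{t}^{\infty}(\mathrm{BMO}_{x}^{-1})$, whose elements need not decay.

In the present paper we show that the cancellation never takes place, for any suitable weak solution in any domain. The reason is a comparison of two lengths. If the vorticity vanishes at time $T$, then at time $T-\tau$ it has to drop off over distances of order $\tau$ at the edge of the region where it is large. On the other hand, finiteness of the dissipation keeps the flow, at most of these times, smooth on a scale much longer than $\tau$. The proof makes this comparison precise by a Carleman estimate backward in time, and by an estimate of Davies' type forward in time which remains valid across singularities.

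The paper is arranged as follows. In Section 2 we state the main theorem and the two-sided estimate, discuss earlier work, and list the consequences. Section 3 contains the tools, among them the two weighted estimates just mentioned. The main results are proved in Section 4. In Section 5 we apply them to weak solutions in critical spaces and to backward uniqueness.

\section{Two-sided estimate at a singular time}

We first describe the setting. Let $\mathcal{O}\subset\R^{3}$ be open and connected. A pair $(u,p)$ is a \emph{suitable weak solution} in $\mathcal{O}\times(T_{0},T]$ if $u\in L_{t}^{\infty}L_{x}^{2}\cap L_{t}^{2}H_{x}^{1}$ and $p\in L^{3/2}$ on every compact cylinder in $\mathcal{O}\times(T_{0},T]$, and if (\ref{eq:ns}) and the local energy inequality
\begin{equation}
L\Big(\frac{|u|^{2}}{2}\Big)+|\nabla u|^{2}+\nabla\cdot(pu)\leq0\label{eq:lei}
\end{equation}
hold in the sense of distributions in $\mathcal{O}\times(T_{0},T)$. Here $u\cdot\nabla\varphi$ is read as $\nabla\cdot(u\varphi)$. We always take the version of $u$ which is weakly continuous in $L_{loc}^{2}$, so that $u(\cdot,t)$ is defined for every $t\in(T_{0},T]$.

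For $z=(x,t)$ let $Q_{r}(z)=B_{r}(x)\times(t-r^{2},t)$. The point $z$ is \emph{regular} if $u$ is essentially bounded in some $Q_{r}(z)$, and \emph{singular} otherwise. The size of the solution at scale $r$ is measured by the dimensionless quantity
\[
\M(z,r)=\frac{1}{r^{2}}\iint_{Q_{r}(z)}\big(|u|^{3}+|p-p_{B_{r}(x)}|^{3/2}\big),
\]
where $p_{B}$ is the mean of $p$ over $B$ at the given time. At each time the singular points form a closed null set, off which $u$ is smooth in $x$. Pointwise values of $u$ and $\omega$ refer to regular points.

The main result of the paper is the following.

\begin{theorem}\label{th:main}
Let $(u,p)$ be a suitable weak solution in $\mathcal{O}\times(T_{0},T]$. If some point of $\mathcal{O}\times\{T\}$ is singular, then
\[
\omega(x,T)\neq0\qquad\textrm{for almost every }x\in\mathcal{O}.
\]
\end{theorem}

It has a quantitative form, in which the hypothesis involves a single cylinder and no smallness.

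\begin{theorem}\label{th:two}
For every $M>0$ and $\theta>0$ there is a constant $c=c(M,\theta)\in(0,1)$ with the following property. Let $(u,p)$ be a suitable weak solution whose domain contains the closure of $Q_{r}(z_{0})$, $z_{0}=(x_{0},T)$, and let $\M(z_{0},r)\leq M$. Suppose that $z_{0}$ is singular, or only that $\Vert u\Vert_{L^{\infty}(Q_{cr}(z_{0}))}\geq1/(cr)$. Then for every $t\in[T-cr^{2},T]$,
\begin{equation}
\frac{c}{r}\leq|u(x,t)|\leq\frac{1}{cr},\qquad\frac{c}{r^{2}}\leq|\omega(x,t)|\leq\frac{1}{cr^{2}}\label{eq:two}
\end{equation}
for all $x\in B_{r}(x_{0})$ outside a set of measure at most $\theta r^{3}$. Moreover, for each such $t$ there is a vector field $\varphi\in C_{0}^{\infty}(B_{1})$ with $\Vert\varphi\Vert_{C^{2}}\leq1$ such that
\begin{equation}
\frac{1}{r^{2}}\int u(x,t)\cdot\varphi\Big(\frac{x-x_{0}}{r}\Big)dx\geq c.\label{eq:weak}
\end{equation}
\end{theorem}

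The idea of detecting a singularity through the profile $u(\cdot,T)$ goes back to \cite{ESS}. There one rescales about a singular point and obtains a solution in the whole space which vanishes at the final time. The $L^{3}$ bound makes this solution bounded outside a large ball, so that backward uniqueness for the vorticity equation can be applied in a half-space. The theorem of \cite{ESS} was extended to the Lorentz spaces $L^{3,q}$, $q<\infty$, by N. C. Phuc \cite{Phuc}, and to the Besov spaces $\dot{B}_{p,q}^{-1+3/p}$ with $3<p,q<\infty$ by I. Gallagher, G. Koch and F. Planchon \cite{GKP}. G. Seregin \cite{Seregin12} showed that an $L^{3}$ bound along a sequence of times suffices, D. Albritton and T. Barker \cite{AB} treated $\dot{B}_{p,\infty}^{-1+3/p}$, $p<\infty$, under a vanishing condition on $u(\cdot,T)$, and T. Tao \cite{Tao21} made the $L^{3}$ theorem quantitative. In these works the finiteness of the spatial exponent supplies a large region of regularity, such as an exterior domain or a thick annulus.

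Less was known for $p=\infty$, the case of the Koch-Tataru space $\mathrm{BMO}^{-1}$ \cite{KT01} and of the largest critical space $\dot{B}_{\infty,\infty}^{-1}$. A. Cheskidov and R. Shvydkoy \cite{CS} proved regularity when $u$ is continuous in time, or has small jumps, in the norm of $B_{\infty,\infty}^{-1}$. G. Seregin and D. Zhou \cite{SZ} proved that a bound in $L_{t}^{\infty}(\dot{B}_{\infty,\infty}^{-1})$ controls all scaled energies, and deduced regularity for axially symmetric solutions. The closest result is that of W. Wang and Z. Zhang \cite{WZ}. They allow two components of $u$ to lie in $L_{t}^{\infty}(\mathrm{BMO}^{-1})$ with final values in $\mathrm{VMO}^{-1}$, provided the third is bounded in $\dot{B}_{p,q}^{-1+3/p}$ with $p,q<\infty$.

Theorem \ref{th:two} needs no region of regularity, and so it covers $p=\infty$. Let $\Delta_{j}$, $j\in\mathbb{Z}$, be the Littlewood-Paley projections, and for $v\in L^{2}(\R^{3})$ set
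\[
a_{j}(v)=2^{-j}\Vert\Delta_{j}v\Vert_{\infty},\qquad\Vert v\Vert_{\dot{B}_{\infty,q}^{-1}}=\Vert(a_{j}(v))\Vert_{\ell^{q}}.
\]
Recall that $\mathrm{BMO}^{-1}\subset\dot{B}_{\infty,\infty}^{-1}$. Hence $a_{j}(v)\rightarrow0$ as $j\rightarrow\infty$ if $v$ belongs to $\mathrm{VMO}^{-1}$, the closure of the Schwartz functions in $\mathrm{BMO}^{-1}$.

\begin{theorem}\label{th:crit}
For every $N>0$ there is $c(N)>0$ such that the following holds. Let $u$ be a Leray-Hopf solution on $\R^{3}\times[0,T]$ with $\Vert u\Vert_{L^{\infty}(\dot{B}_{\infty,\infty}^{-1})}\leq N$. If $t\in(0,T]$ and
\[
\limsup_{j\rightarrow\infty}a_{j}(u(\cdot,t))<c(N),
\]
then $u$ has no singular point at time $t$. In particular:

1) A Leray-Hopf solution in $L^{\infty}(0,T;\mathrm{BMO}^{-1})$ is regular at every time $t\in(0,T]$ at which $u(\cdot,t)\in\mathrm{VMO}^{-1}$.

2) A Leray-Hopf solution in $L^{\infty}(0,T;\dot{B}_{\infty,q}^{-1})$, where $1\leq q<\infty$, is smooth on $\R^{3}\times(0,T]$.
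\end{theorem}

Each of the spaces $L^{3}$, $L^{3,q}$ and $\dot{B}_{p,q}^{-1+3/p}$ with $q<\infty$ embeds in some $\dot{B}_{\infty,\tilde{q}}^{-1}$ with $\tilde{q}<\infty$. Thus, for solutions of finite energy, 2) contains the criteria of \cite{ESS,Phuc,GKP}.

\begin{theorem}\label{th:rate}
Let $u$ be a Leray-Hopf solution on $\R^{3}\times[0,T]$ with a singular point $(x_{0},T)$. Suppose that the singularity is of Type I, in the sense that
\begin{equation}
\sup_{0<t<T}\sqrt{T-t}\,\Vert u(\cdot,t)\Vert_{\infty}\leq N\qquad\textrm{or}\qquad\sup_{0<t<T}\Vert u(\cdot,t)\Vert_{\dot{B}_{\infty,\infty}^{-1}}\leq N.\label{eq:typeI}
\end{equation}
Then (\ref{eq:two}) holds for all small $r$, with $c$ depending only on $N$ and $\theta$. There is also $c(N)>0$ such that, for all $t<T$ close to $T$ and all $1\leq q<\infty$,
\begin{equation}
\Vert u(\cdot,t)\Vert_{\dot{B}_{\infty,q}^{-1}}\geq c(N)\Big(\log\frac{1}{T-t}\Big)^{1/q}.\label{eq:rate}
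\end{equation}
\end{theorem}

Since $L^{3}\subset\dot{B}_{\infty,3}^{-1}$, this gives $\Vert u(\cdot,t)\Vert_{3}^{3}\geq c\log\frac{1}{T-t}$. T. Barker and C. Prange \cite{BP} proved this rate, with explicit constants, under the stronger assumption $u\in L_{t}^{\infty}L_{x}^{3,\infty}$.

\begin{theorem}[Backward uniqueness]\label{th:bu}
Let $(u,p)$ be a suitable weak solution in $\R^{3}\times(0,T]$ such that $\sup_{x}\M((x,t),r)<\infty$ whenever $0<r^{2}<t\leq T$. If $\omega(\cdot,T)$ vanishes on a set of positive measure, then $u$ is independent of $x$ on $(0,T]$. In particular, if $u$ and $p$ are periodic in space and $u(\cdot,T)=0$, then $u\equiv0$.
\end{theorem}

Backward uniqueness for strong solutions is due to C. Bardos and L. Tartar \cite{BT}. For periodic weak solutions we are not aware of an earlier proof that extinction in finite time is impossible. Forward uniqueness, by contrast, fails for suitable Leray-Hopf solutions in $\R^{3}$ according to the recent preprint \cite{HQSZ}.

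We do not prove that a bound in $L_{t}^{\infty}(\mathrm{BMO}^{-1})$ alone implies regularity. What we prove is that a singularity in this class has a final profile of size $1/r$ at every small scale $r$. The constants in Theorems \ref{th:two}--\ref{th:rate} come from a compactness argument and are not explicit.

\section{Some technical results}

From now on $C$ denotes an absolute constant, which may change from line to line. We begin with the standard facts of the partial regularity theory, for which see \cite{CKN,Lin,LS,ESS,RS,Seregin-book}. They rest on estimates in backward cylinders, and so they hold up to and including the final time.

\begin{proposition}\label{prop:ckn}
Let $(u,p)$ be a suitable weak solution in $\mathcal{O}\times(T_{0},T]$.

1) There is an absolute constant $\varepsilon_{*}>0$ such that if $\M(z,r)\leq\varepsilon_{*}$, then $z$ is regular and $|\nabla^{k}u|\leq C_{k}r^{-1-k}$ on the closure of $Q_{r/2}(z)$ for all $k\geq0$.

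2) The set $S$ of singular points is relatively closed and has one-dimensional parabolic Hausdorff measure zero. Off $S$, the field $u$ and all its spatial derivatives are continuous.

3) Let $(u_{k},p_{k})$ be suitable weak solutions whose quantities $\M((0,0),1)$ are bounded. Then a subsequence of $u_{k}$ converges in $L_{loc}^{3}$ to the velocity $u_{\infty}$ of a suitable weak solution in $B_{1}\times(-1,0]$. Every regular point of $u_{\infty}$ has a neighborhood in $B_{1}\times(-1,0]$ on which this subsequence is eventually regular and converges uniformly, together with all spatial derivatives.
\end{proposition}

The next lemma is a form of the spatial analyticity proved by C. Kahane \cite{Kahane}. We include a proof because we need it at the final time.

\begin{lemma}\label{lem:an}
There is an absolute constant $A$ such that, if a suitable weak solution satisfies $|u|\leq\mu\leq1/r$ in $Q_{r}(z)$, then $|\partial_{x}^{\alpha}u(z)|\leq\mu(A/r)^{|\alpha|}|\alpha|!$ for every multi-index $\alpha$. In particular $u(\cdot,T)$ is real analytic near every regular point $(x,T)$.
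\end{lemma}

\begin{proof}
Suppose that $\nabla\cdot U=0$ and $(\partial_{t}-\Delta)\nabla\times U=\nabla\cdot F$ in $Q_{\rho}$. Then
\begin{equation}
\Vert\nabla U\Vert_{L^{\infty}(Q_{\rho/2})}\leq C\rho^{-1}\Vert U\Vert_{L^{\infty}(Q_{\rho})}+C\rho\Vert F\Vert_{L^{\infty}(Q_{\rho})}.\label{eq:lin}
\end{equation}
Indeed, for $\rho=1$, $\nabla\times U$ is the sum of the heat potential of $\nabla\cdot(F1_{Q_{1}})$ and a caloric function. So it is bounded in $L_{t}^{\infty}C_{x}^{1/2}(Q_{3/4})$ by the right-hand side, and Schauder's estimate for $-\Delta U=\nabla\times\nabla\times U$ gives (\ref{eq:lin}).

After shrinking the cylinder and rescaling, we may assume that $r=1$, $z=0$, and that each spatial derivative of $u$ is bounded on $Q_{1}$. Let $d=\min(1-|x|,\sqrt{1+t})$ and $m_{k}=\frac{1}{k!}\max_{|\alpha|=k}\sup_{Q_{1}}d^{k}|\partial^{\alpha}u|$. Apply (\ref{eq:lin}) to $U=\partial^{\alpha}u$, $|\alpha|=k$, on a cylinder of radius $\theta d/(k+1)$, where $\theta\leq1/2$. The entries of $F$ are $\partial^{\alpha}(\omega_{i}u_{l}-u_{i}\omega_{l})$, so the Leibniz rule gives
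\[
m_{k+1}\leq\frac{C}{\theta}m_{k}+\frac{C\theta}{k+1}\sum_{i=0}^{k}m_{i}m_{k+1-i}.
\]
Fix $\theta$ with $C\theta\leq1/4$ and let $A=2C/\theta$. Since $m_{0}\leq\mu\leq1$, induction yields $m_{k}\leq\mu A^{k}$.
\end{proof}

We shall localize a solution at the cost of a force. By a \emph{localized solution} on a bounded time interval we mean a triple $(u,p,f)$ on $\R^{3}$, supported in a fixed ball, with $u\in L_{t}^{\infty}L_{x}^{2}\cap L_{t}^{2}H_{x}^{1}$, $p\in L^{3/2}$ and $f\in L_{t}^{3/2}C_{x}^{1}$, such that $Lu+\nabla p=f$, $\nabla\cdot u=0$, and (\ref{eq:lei}) holds with $f\cdot u$ on the right-hand side. For such a solution
\begin{equation}
\nabla p=\nabla p_{0}+\nabla p_{1},\qquad p_{0}=(-\Delta)^{-1}\partial_{i}\partial_{l}(u_{i}u_{l}),\qquad\nabla p_{1}=\nabla\Delta^{-1}\nabla\cdot f,\label{eq:press}
\end{equation}
and $\nabla p_{1}\in L_{t}^{3/2}(L_{x}^{2}\cap L_{x}^{\infty})$. The following fact is due to C. Foias, C. Guillop\'e, R. Temam and L. Tartar \cite{FGT}; see also \cite{Tao13}.

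\begin{lemma}\label{lem:speed}
A localized solution satisfies $u\in L_{t}^{1}L_{x}^{\infty}$.
\end{lemma}

\begin{proof}
By Duhamel's formula and Bernstein's inequality, for $j\geq0$,
\[
\Vert\Delta_{j}u\Vert_{L^{1}L^{\infty}}\leq C2^{-j/2}\big(\Vert u\Vert_{L^{\infty}L^{2}}+\Vert f\Vert_{L^{1}L^{2}}\big)+C2^{j/2}\Vert\Delta_{j}(u\otimes u)\Vert_{L^{1}L^{2}}.
\]
This is summable in $j$ by the product law $\Vert u\otimes u\Vert_{\dot{B}_{2,1}^{1/2}}\leq C\Vert\nabla u\Vert_{2}^{2}$ (see \cite{BCD}, Chapter 2). The low frequencies are bounded by $C\Vert u\Vert_{2}$.
\end{proof}

Upper Gaussian bounds are usually proved with the exponential weights of E. B. Davies \cite{Davies}, as in \cite{QX}. The weighted $L^{2}$-norm of $\omega$ cannot be followed through a singular time. We observe that the weighted $H^{-1}$-norm can, and that it obeys a linear inequality. Let $G=(1-\Delta)^{-1}$ and set
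\begin{equation}
w=Gu,\qquad\zeta=\nabla\times w=G\omega,\qquad v=u-w=-\Delta w=\nabla\times\zeta.\label{eq:split}
\end{equation}
The proposition below is related to Tao's localization of the enstrophy of smooth solutions \cite{Tao13}, where $\Vert u\Vert_{\infty}$ also plays the role of a speed of propagation. Splitting off a spatially smooth part of $u$ in the local energy inequality is a device used by J. Wolf \cite{Wolf} and H. Kwon \cite{Kwon}.

\begin{proposition}\label{prop:davies}
There is an absolute constant $C_{0}\geq1$ with the following property. Let $(u,p,f)$ be a localized solution, $R\in\R$, and $\psi(x)=\frac{1}{4}(R-\sqrt{1+|x|^{2}})$. Then for almost every $t_{1}$ and every $t_{2}>t_{1}$,
\begin{multline*}
\Vert e^{\psi}v(t_{2})\Vert_{2}+\Big(\int_{t_{1}}^{t_{2}}\Vert e^{\psi}\nabla v\Vert_{2}^{2}dt\Big)^{1/2}\\
\leq C_{0}\exp\Big[C_{0}\int_{t_{1}}^{t_{2}}(1+\Vert u\Vert_{\infty})dt\Big]\Big(\Vert e^{\psi}\omega(t_{1})\Vert_{2}+\int_{t_{1}}^{t_{2}}\Vert e^{\psi}f\Vert_{2}dt\Big).
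\end{multline*}
\end{proposition}

\begin{proof}
Write $\Vert\cdot\Vert_{\psi}=\Vert e^{\psi}\cdot\Vert_{2}$. We have $|\nabla\psi|\leq1/4$ and $|\nabla^{2}\psi|\leq C$, and $G$ has the kernel $e^{-|x|}/(4\pi|x|)$. Hence $G$ and $\nabla G$ are bounded for $\Vert\cdot\Vert_{\psi}$ and for $\Vert\cdot\Vert_{\infty}$. It follows that $\Vert(1-\Delta)(e^{\psi}Gk)\Vert_{2}\leq C\Vert k\Vert_{\psi}$, so $\nabla^{2}G$ is also bounded for $\Vert\cdot\Vert_{\psi}$.

Define
\[
F=v\cdot\nabla w+\zeta\times w-f,\qquad P=u\cdot\nabla v+F=\partial_{i}(u_{i}v)+F.
\]
Since $u\cdot\nabla w=v\cdot\nabla w+\zeta\times w+\frac{1}{2}\nabla|w|^{2}$, the equation for $u$ reads
\[
(\partial_{t}-\Delta)u+P+\nabla\big(p+\tfrac{1}{2}|w|^{2}\big)=0.
\]
Apply $1-G$ and $G\nabla\times$ to it. With $\pi=(1-G)(p+\frac{1}{2}|w|^{2})=G\nabla\cdot P$, we get
\begin{equation}
Lv+\nabla\pi=GP-F,\qquad(\partial_{t}-\Delta)\zeta=-G\nabla\times P.\label{eq:veq}
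\end{equation}
Let $Y=\Vert v\Vert_{\psi}^{2}+\Vert\zeta\Vert_{\psi}^{2}$. The mapping properties of $G$ give
\begin{equation}
\Vert F\Vert_{\psi}+\Vert GP\Vert_{\psi}+\Vert\pi\Vert_{\psi}+\Vert G\nabla\times P\Vert_{\psi}\leq C\Vert u\Vert_{\infty}Y^{1/2}+C\Vert f\Vert_{\psi}.\label{eq:terms}
\end{equation}

Next we check that $v$ inherits the local energy inequality. We have $w\in L^{\infty}H^{2}\cap L^{2}H^{3}$, and $\partial_{t}w,Lw\in L^{1}L^{2}$ by the equation and Lemma \ref{lem:speed}. So $w$ times a test function may be used to test the equation for $u$, and in the sense of distributions
\begin{align*}
L(u\cdot w)+2\nabla u:\nabla w & =u\cdot Lw+w\cdot f-\nabla\cdot(pw),\\
L(\tfrac{1}{2}|w|^{2})+|\nabla w|^{2} & =w\cdot Lw.
\end{align*}
Subtract the first identity from the local energy inequality for $u$, and add the second. By (\ref{eq:veq}) we have $f-Lw=GP-F+\nabla(p-\pi)$, so the result is
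\[
L(\tfrac{1}{2}|v|^{2})+|\nabla v|^{2}+\nabla\cdot(\pi v)\leq v\cdot(GP-F).
\]
Integrate this against $e^{2\psi}$, and test the equation for $\zeta$ with $e^{2\psi}\zeta$. Using (\ref{eq:terms}) we find that
\[
Y'+\Vert\nabla v\Vert_{\psi}^{2}\leq C(1+\Vert u\Vert_{\infty})Y+C\Vert f\Vert_{\psi}Y^{1/2}
\]
as distributions in $t$. Since $Y\leq C\Vert\omega\Vert_{\psi}^{2}$ by (\ref{eq:split}), Gronwall's inequality proves the claim for almost all $t_{1}<t_{2}$. It extends to all $t_{2}$ by weak continuity.
\end{proof}

The last tool is a Carleman estimate for the backward heat operator $\partial_{s}+\Delta$. Its weight has a gradient of order $1/\tau$ up to a boundary which has a corner in time. The corner is paid for by convexity at every dyadic distance from it, and this is why its opening $\varepsilon$ must be of order $1/\log(1/\tau)$. Distributing the convexity of a weight over dyadic scales is a known technique; see H. Koch and D. Tataru \cite{KT09}.

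Fix $\eta=10^{-4}$, and let
\begin{equation}
0<\tau<\tfrac{1}{3},\qquad\tfrac{1}{2}\leq R\leq2,\qquad\tau\leq s_{0}\leq2\tau,\qquad0<\varepsilon\log(1/\tau)\leq\eta.\label{eq:par}
\end{equation}
For $x\in\R^{3}$ and $s\geq s_{0}$ put
\[
y=\frac{R^{2}-|x|^{2}}{4s},\qquad y_{*}=\frac{R^{2}}{8\tau},\qquad\sigma=\frac{R^{2}}{4s}-y_{*},\qquad h=y_{0}+\varepsilon|\sigma|+\frac{\eta\sigma^{2}}{y_{*}},
\]
where $y_{0}\geq12$ is a constant. On the set $\Omega=\{(x,s):s\geq s_{0},\ y\geq h\}$ define
\[
\phi=\Phi(y,\sigma)=\frac{y}{8}+100\varepsilon y\log y-\varepsilon\sqrt{y^{2}+\sigma^{2}}-\frac{\eta\sigma^{2}}{y_{*}},\qquad\gamma=\frac{1}{\tau}+\frac{\varepsilon}{\tau^{2}y}.
\]
On $\Omega$ we have $|\sigma|\leq y_{*}$ and $y\leq1/\tau$. If $s\geq4\tau$ then $|\sigma|\geq y_{*}/2$, so that $R^{2}/(4s)\geq y\geq\eta y_{*}/4$. Hence, on $\Omega$,
\begin{equation}
\tau\leq s\leq\frac{8\tau}{\eta},\qquad\frac{y}{10}-h\leq\phi\leq\frac{y}{4}-h+y_{0}.\label{eq:phi}
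\end{equation}

\begin{proposition}\label{prop:carl}
There are absolute constants $y_{0}$ and $C$ such that, under (\ref{eq:par}),
\begin{equation}
\iint_{\Omega}e^{2\phi}\gamma\big(|\nabla U|^{2}+\tau^{-2}|U|^{2}\big)dxds\leq C\iint_{\Omega}e^{2\phi}|\partial_{s}U+\Delta U|^{2}dxds\label{eq:carl}
\end{equation}
for every function $U$ on $\R^{3}\times[s_{0},\infty)$ which is supported in $\Omega$, is Lipschitz together with its spatial derivatives, and vanishes at $s=s_{0}$.
\end{proposition}

\begin{proof}
Let $Z=e^{\phi}U$. Then $e^{\phi}(\partial_{s}+\Delta)U=\mathcal{S}Z+\mathcal{A}Z$, where
\[
\mathcal{S}=\Delta+\kappa,\qquad\kappa=|\nabla\phi|^{2}-\partial_{s}\phi,\qquad\mathcal{A}=X-\Delta\phi,\qquad X=\partial_{s}-2\nabla\phi\cdot\nabla.
\]
Integration by parts gives
\begin{equation}
2\iint s\,\mathcal{S}Z\,\mathcal{A}Z=\iint s\Big[4\nabla^{2}\phi(\nabla Z,\nabla Z)+\frac{|\nabla Z|^{2}}{s}+\Big(-X\kappa-\frac{\kappa}{s}-\Delta^{2}\phi\Big)Z^{2}\Big].\label{eq:comm}
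\end{equation}
By (\ref{eq:par}), on $\Omega$ we have
\[
\tfrac{1}{10}\leq\Phi_{y}\leq\tfrac{1}{4},\qquad|\Phi_{\sigma}|\leq3\eta,\qquad\Phi_{yy}\geq0,\qquad|\partial_{y}^{k}\Phi|\leq C\varepsilon y^{1-k}\quad(k=2,3,4).
\]
Since $\nabla^{2}\phi=\Phi_{yy}\nabla y\otimes\nabla y-\frac{1}{2s}\Phi_{y}I$, the sum of the two gradient terms in (\ref{eq:comm}) is non-negative.

For the remaining term put $a=|\nabla y|^{2}=|x|^{2}/(4s^{2})$ and $b=R^{2}/(4s^{2})$. Then $0\leq a\leq b$, $\partial_{s}y=-y/s=a-b$ and $\partial_{s}\sigma=-b$, so
\[
\kappa=\Phi_{y}^{2}a+\Phi_{y}(b-a)+\Phi_{\sigma}b,\qquad\big(\tfrac{1}{100}-3\eta\big)b\leq\kappa\leq b.
\]
With $\mu=b-a+2\Phi_{y}a\in[b/5,b]$ we have
\[
Xy=-\mu,\qquad X\sigma=-b,\qquad Xa=-\frac{2(1-\Phi_{y})a}{s},\qquad Xb=-\frac{2b}{s},
\]
and therefore
\[
-X\kappa-\frac{\kappa}{s}=\frac{\kappa}{s}+\frac{2\Phi_{y}^{2}(1-\Phi_{y})a}{s}+\big(\mu^{2}\Phi_{yy}+2\mu b\Phi_{y\sigma}+b^{2}\Phi_{\sigma\sigma}\big).
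\]
The Hessian of $\sqrt{y^{2}+\sigma^{2}}$ has norm at most $1/y$, and $b/y_{*}\leq2/s$. So the last bracket is at least
\[
\frac{100\varepsilon\mu^{2}}{y}-\frac{\varepsilon(\mu^{2}+b^{2})}{y}-\frac{2\eta b^{2}}{y_{*}}\geq\frac{2\varepsilon b^{2}}{y}-\frac{4\eta b}{s}.
\]
Moreover, since $1/s\leq b/y$,
\[
|\Delta^{2}\phi|\leq C\Big(a^{2}|\partial_{y}^{4}\Phi|+\frac{a}{s}|\partial_{y}^{3}\Phi|+\frac{1}{s^{2}}|\partial_{y}^{2}\Phi|\Big)\leq\frac{C\varepsilon b^{2}}{y^{3}}\leq\frac{\varepsilon b^{2}}{y}
\]
if $y_{0}$ is large enough. The coefficient of $Z^{2}$ in the square bracket of (\ref{eq:comm}) is thus at least $b/(200s)+\varepsilon b^{2}/y$. By (\ref{eq:phi}), $s$ is comparable to $\tau$ and $b$ to $\tau^{-2}$. Hence
\[
\iint\big(|\mathcal{S}Z|^{2}+\gamma\tau^{-2}Z^{2}\big)\leq C\iint|\mathcal{S}Z+\mathcal{A}Z|^{2}.
\]
Finally, at each time
\[
\int\gamma|\nabla Z|^{2}=\int\big(\gamma Z(\kappa Z-\mathcal{S}Z)-Z\nabla\gamma\cdot\nabla Z\big).
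\]
As $\gamma+\kappa\leq C\tau^{-2}$ and $|\nabla\gamma|\leq C\gamma/\tau$, this implies $\int\gamma|\nabla Z|^{2}\leq C\int(|\mathcal{S}Z|^{2}+\gamma\tau^{-2}Z^{2})$. Since $|\nabla\phi|\leq C/\tau$, (\ref{eq:carl}) follows.
\end{proof}

\section{Proof of the two-sided estimate}

We first prove Theorem \ref{th:main}, by contradiction. Take $T=0$ and let $\Sigma=\{x:(x,0)\in S\}$. Suppose that $\Sigma$ contains a point $x_{0}$ and that $\omega(\cdot,0)$ vanishes on a set of positive measure. The set $\Sigma$ is relatively closed and has length zero, so $\mathcal{O}\setminus\Sigma$ is connected. By Lemma \ref{lem:an}, $\omega(\cdot,0)=0$ on all of $\mathcal{O}\setminus\Sigma$.

We localize in the manner of J. Neustupa and P. Penel \cite{NP}. Fix a small $\delta>0$. By Proposition \ref{prop:ckn}, there is a small closed shell $\{\rho_{1}\leq|x-x_{0}|\leq\rho_{2}\}$, with $\overline{B}_{\rho_{2}}(x_{0})\subset\mathcal{O}$, a neighborhood of which contains no singular point for $-\delta\leq t\leq0$. Near the shell all spatial derivatives of $u$ are bounded. From $-\Delta p=\partial_{i}u_{l}\partial_{l}u_{i}$ and (\ref{eq:ns}), all spatial derivatives of $p$ and of $\partial_{t}u$ belong to $L_{t}^{3/2}L_{x}^{\infty}$ there. Let $\chi$ be a smooth cut-off function, equal to $1$ on $B_{\rho_{1}}(x_{0})$, whose gradient is supported in the interior of the shell. Let $\mathcal{B}$ be Bogovskii's right inverse of the divergence in the shell (see \cite{Galdi}, Section III.3). Replace $(u,p)$ by $(\chi u-\mathcal{B}(u\cdot\nabla\chi),\chi p)$. This is a localized solution on $[-\delta,0]$, whose force $f$ is supported in the shell, and which agrees with the original solution in $B_{\rho_{1}}(x_{0})$.

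Now choose $x_{1}\notin\Sigma$ with $|x_{1}-x_{0}|<\rho_{1}/4$. Move $x_{1}$ to the origin, and rescale so that its distance to $\Sigma$ is $1$. We arrive at a localized solution on some interval $[-\delta,0]$ such that
\begin{equation}
f=0\textrm{ in }B_{3},\qquad\mathrm{dist}(0,\Sigma)=1,\qquad\omega(\cdot,0)=0\textrm{ in }B_{1}.\label{eq:setup}
\end{equation}
We set $|u|=\infty$ at singular points, which makes $|u|^{-2}$ lower semi-continuous on $\R^{3}\times[-\delta,0]$. Define
\[
\Theta(t)=\Vert\nabla u(\cdot,t)\Vert_{2}^{2}+\Vert u(\cdot,t)\Vert_{\infty},\qquad g(t)=\Vert f(\cdot,t)\Vert_{\infty}+\Vert\nabla p_{1}(\cdot,t)\Vert_{\infty}.
\]
Then $\Theta\in L^{1}$ by Lemma \ref{lem:speed}, and $g\in L^{3/2}$. Both terms of $\Theta$ scale like a velocity.

The proof has three steps. We find a cone in space-time inside which $u$ obeys a pointwise bound, and on whose future side the bound is attained. We then use (\ref{eq:setup}) to show that the vorticity is very small on the widest section of the cone. Finally we carry this smallness forward in time, and find that the bound cannot be attained.

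Throughout, $\Lambda=16C_{0}$, with $C_{0}$ from Proposition \ref{prop:davies}, and $K\geq32$ is an absolute constant to be fixed in Section \ref{sec:back}.

\subsection{Choice of a touching cone}

For an integer $j\geq3$ let
\begin{equation}
\tau=\tau_{j}=2^{-j},\qquad V=V_{j}=\frac{\eta}{Kj\tau}.\label{eq:V}
\end{equation}

\begin{lemma}\label{lem:cone}
Along a sequence $j\rightarrow\infty$ there are times $t_{*}\in(-\tau,-\tau/8)$, radii $R\rightarrow1$, and points $(x',t')$ with $t_{*}\leq t'\leq0$, such that
\begin{equation}
\sup_{0<r\leq\tau/16}\frac{1}{r}\int_{t_{*}-r}^{t_{*}+r}\Theta\,dt=o(V),\label{eq:good}
\end{equation}
\begin{equation}
\frac{V}{|u(x,t)|^{2}}\geq R-|x|-2V|t-t_{*}|\qquad\textrm{for all }x\textrm{ and }|t-t_{*}|\leq\frac{\tau}{16},\label{eq:cone}
\end{equation}
and
\begin{equation}
R-|x'|=V(t'-t_{*})+\Lambda\int_{t_{*}}^{t'}\Theta\,dt+\frac{V}{|u(x',t')|^{2}}.\label{eq:touch}
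\end{equation}
\end{lemma}

\begin{proof}
For any $V>0$ and $t\in[-\delta,0]$ define
\[
\rho_{V}(t)=\min_{(\xi,s)\in\R^{3}\times[-\delta,0]}\Big\{|\xi|-\Lambda\int_{s}^{0}\Theta+V|t-s|+\frac{V}{|u(\xi,s)|^{2}}\Big\}.
\]
The minimum is attained by lower semi-continuity, and $\rho_{V}$ is $V$-Lipschitz. The function $m(V)=\rho_{V}(0)$ is non-decreasing, and $m\leq1$ by (\ref{eq:setup}). As $V\rightarrow\infty$ the minimizers for $m(V)$ stay bounded and satisfy $s\rightarrow0$ and $|u(\xi,s)|\rightarrow\infty$. So they accumulate on $\Sigma\times\{0\}$, and $m(V)\rightarrow1$.

The intervals $[V_{j}/16,V_{j}]$ have bounded overlap, and so do the intervals $[-2\tau_{j},-\tau_{j}/16]$. Therefore
\[
d_{j}=m(V_{j})-m(V_{j}/16)+\int_{-2\tau_{j}}^{-\tau_{j}/16}\Theta\,dt
\]
is summable. Since $\sum1/j=\infty$, there is a sequence along which $jd_{j}\rightarrow0$, that is, $d_{j}=o(V\tau)$. We work along this sequence, with $j$ large.

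Consider the minimum which defines $\rho_{V}(-\tau)$. For every $s\leq0$ we have $|s+\tau|\geq(|s|-\tau)/16$. Hence
\[
\rho_{V}(-\tau)\geq m(V/16)-\frac{V\tau}{16}\geq\rho_{V}(0)-\frac{V\tau}{4}.
\]
Let $J$ be the set of $t\in(-\tau,0)$ at which $\rho_{V}'(t)$ exists and is less than $V$. Then
\[
V(\tau-|J|)-V|J|\leq\rho_{V}(0)-\rho_{V}(-\tau)\leq\frac{V\tau}{4},
\]
so $|J|\geq3\tau/8$ and $|J\cap(-\tau,-\tau/8)|\geq\tau/4$. By the Hardy-Littlewood maximal inequality, this last set contains a point $t_{*}$ at which the left-hand side of (\ref{eq:good}) is at most $Cd_{j}/\tau=o(V)$.

Let $(x',t')$ be a minimizer for $\rho_{V}(t_{*})$. If $t'<t_{*}$, then $\rho_{V}(t)\leq\rho_{V}(t_{*})-V(t_{*}-t)$ for $t'<t<t_{*}$, which is impossible for $t_{*}\in J$. Thus $t'\geq t_{*}$. Set $R=\rho_{V}(t_{*})+\Lambda\int_{t_{*}}^{0}\Theta$. Then $R\rightarrow1$, because $V\tau\rightarrow0$. By the definition of $\rho_{V}(t_{*})$,
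\[
\frac{V}{|u(x,t)|^{2}}\geq R-|x|-V|t-t_{*}|-\Lambda\int_{t_{*}}^{t}\Theta
\]
for all $(x,t)$, with equality at $(x',t')$. This gives (\ref{eq:touch}) and, in view of (\ref{eq:good}), also (\ref{eq:cone}).
\end{proof}

In the next two subsections all limits, and the symbol $o(\cdot)$, refer to this sequence. We introduce the length
\begin{equation}
\ell=\frac{\Lambda}{V}=\frac{\Lambda K}{\eta}\,j\tau.\label{eq:ell}
\end{equation}
It exceeds $\tau$ by a large multiple of $\log(1/\tau)$.

\subsection{The backward estimate}\label{sec:back}

In this part we prove the following.

\begin{lemma}\label{lem:back}
If the absolute constant $K$ is large enough, then
\begin{equation}
\frac{1}{\ell}\int_{t_{*}-2\ell^{2}}^{t_{*}}\int_{\R^{3}}e^{(R-|x|)/\ell}|\omega|^{2}dxdt\rightarrow0.\label{eq:back}
\end{equation}
\end{lemma}

\begin{proof}
We use Proposition \ref{prop:carl} with
\[
s=2\tau-(t-t_{*}),\qquad s_{0}=2\tau+t_{*},\qquad\varepsilon=KV\tau=\eta/j.
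\]
The conditions (\ref{eq:par}) hold for large $j$, the value $s_{0}$ corresponds to $t=0$, and $\sigma=y_{*}(t-t_{*})/s$. We regard $\Omega$ as a set of points $(x,t)$. We claim that for large $j$ it consists of regular points, and
\begin{equation}
|u|^{2}+\tau^{2}|\nabla u|^{2}+\tau^{4}|\nabla^{2}u|^{2}\leq\frac{C}{K}\gamma\qquad\textrm{on }\Omega.\label{eq:coef}
\end{equation}
Note that $R-|x|\geq(R^{2}-|x|^{2})/(2R)=2sy/R$ on $\Omega$.

Suppose first that $|t-t_{*}|\geq\tau/32$. Since $y\geq\eta\sigma^{2}/y_{*}$ and $s$ is comparable to $\tau$, we get $R-|x|\geq c_{1}$ for an absolute constant $c_{1}>0$. As $R\rightarrow1$, such points lie in $\overline{B}_{1-c_{1}/2}\times[-C\tau,0]$ for large $j$. By (\ref{eq:setup}), the left-hand side of (\ref{eq:coef}) is bounded there independently of $j$, while $\gamma\geq1/\tau\rightarrow\infty$.

Suppose next that $|t-t_{*}|\leq\tau/32$. From $y\geq\varepsilon|\sigma|$ and $K\geq32$ we get $2V|t-t_{*}|\leq sy/R$. Hence
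\[
R-|x|-2V|t-t_{*}|\geq\frac{sy}{R}\geq\frac{\tau y}{2}.
\]
Over the cylinder $Q_{\tau}(x,t)$ the left-hand side changes by at most $3\tau\leq\tau y/4$. By (\ref{eq:cone}), on this cylinder
\[
|u|^{2}\leq\frac{4V}{\tau y}=\frac{4}{K}\cdot\frac{\varepsilon}{\tau^{2}y}\leq\frac{1}{\tau^{2}},
\]
where $y$ is evaluated at $(x,t)$. Lemma \ref{lem:an} now gives (\ref{eq:coef}).

Let $\chi_{0}$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and let $U=\chi_{0}(y/h)\,\omega$. The section of $\Omega$ at $t=0$ falls under the first case above, so it lies in $B_{1}$. Hence $U=0$ at $s=s_{0}$, by (\ref{eq:setup}). The gradient of $\chi_{0}(y/h)$ is bounded by $C/\tau$, and its time derivative and Laplacian by $C/\tau^{2}$. Since $\gamma\leq2\tau^{-2}$, the vorticity equation (\ref{eq:vort}) and (\ref{eq:coef}) give
\[
|\partial_{s}U+\Delta U|^{2}\leq\frac{C}{K}\gamma\big(|\nabla U|^{2}+\tau^{-2}|U|^{2}\big)+C\tau^{-8}1_{\{h\leq y\leq2h\}}.
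\]
Apply (\ref{eq:carl}) to the components of $U$, and fix $K$ so large that the first term is absorbed. By (\ref{eq:phi}), $\phi\leq y_{0}$ where $y\leq2h$. We obtain
\begin{equation}
\iint_{\Omega\cap\{y\geq2h\}}e^{2\phi}|\omega|^{2}dxdt\leq C\tau^{-8}.\label{eq:carlout}
\end{equation}

Now let $t_{*}-2\ell^{2}\leq t\leq t_{*}$. Then $|\sigma|\leq C\ell^{2}/\tau^{2}$. So $\varepsilon|\sigma|\leq CK\Lambda\ell/\tau$, and $\sigma^{2}/y_{*}\leq C\ell^{4}/\tau^{3}\rightarrow0$. Thus $h\leq C_{1}\ell/\tau$ for an absolute constant $C_{1}\geq1$. Also $s/\tau\rightarrow2$, so $y\geq(R-|x|)/(10\tau)$ for $|x|\leq R$ and large $j$. If $R-|x|\geq200C_{1}\ell$, then $y\geq20h$, and by (\ref{eq:phi}) and (\ref{eq:ell}),
\[
2\phi\geq\frac{y}{10}\geq\frac{R-|x|}{100\tau}\geq100j\,\frac{R-|x|}{\ell}\geq\frac{R-|x|}{\ell}+99j.
\]
By (\ref{eq:carlout}), these points contribute at most $C\ell^{-1}\tau^{-8}e^{-99j}\rightarrow0$ to (\ref{eq:back}). At all other points the weight in (\ref{eq:back}) is at most $e^{200C_{1}}$. By (\ref{eq:good}), they contribute $o(V\ell)=o(1)$.
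\end{proof}

\subsection{The forward estimate}

We now take $\ell$ as the unit of length and $t_{*}$ as the origin of time. That is, we replace $u$ by $\ell u(\ell x,t_{*}+\ell^{2}t)$, rescale $p,f,\Theta,g,R,x',t'$ accordingly, and keep the same letters. The speed $V$ becomes $V\ell=\Lambda$, and (\ref{eq:touch}) reads
\begin{equation}
D:=R-|x'|=\Lambda\Big(t'+\int_{0}^{t'}\Theta\,dt+\frac{1}{|u(x',t')|^{2}}\Big),\qquad t'\geq0.\label{eq:D}
\end{equation}
Put $H=1+D$. We are going to show that $(x',t')$ is regular for large $j$ and that
\begin{equation}
|u(x',t')|=o(H^{-1/2}).\label{eq:goal}
\end{equation}
This contradicts (\ref{eq:D}), which gives $|u(x',t')|^{-2}\leq D<H$.

We first record what is known in the new units. We have $R\leq2/\ell$ and $H\leq3/\ell$, and $f$ vanishes for $|x|<3/\ell$. With $\psi$ as in Proposition \ref{prop:davies}, $e^{\psi}\leq e^{-1/(4\ell)}$ on the support of $f$. By scaling,
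\begin{equation}
\int\Vert e^{\psi}f\Vert_{2}\,dt=o(1),\qquad\int g\,dt=O(\ell),\qquad\int g^{3/2}dt=o(1).\label{eq:force}
\end{equation}
Let $I=\int_{-2}^{t'}\Theta\,dt$. By (\ref{eq:good}) we have $\int_{-2}^{0}\Theta=o(1)$, so $I\leq H$ for large $j$ by (\ref{eq:D}). If $t'\leq\tau/(16\ell^{2})$, then (\ref{eq:good}) gives $I=o(H)$. Otherwise $H\geq t'>\tau/(16\ell^{2})\rightarrow\infty$. In both cases
\begin{equation}
I\leq H,\qquad I=o(H^{2}).\label{eq:I}
\end{equation}
By (\ref{eq:good}) and Lemma \ref{lem:back}, there is a set of times $t_{1}\in(-2,-1)$ of positive measure on which
\begin{equation}
\Theta(t_{1})+\int e^{R-|x|}|\omega(x,t_{1})|^{2}dx=o(1).\label{eq:t1}
\end{equation}
We fix such a $t_{1}$, outside the null sets of exceptional initial times for the two energy estimates which follow.

Split $u=v+w$ as in (\ref{eq:split}). Since $e^{2\psi}\leq1+e^{R-|x|}$, we have $\Vert e^{\psi}\omega(t_{1})\Vert_{2}=o(1)$. By (\ref{eq:D}),
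\[
C_{0}\int_{t_{1}}^{t'}(1+\Vert u\Vert_{\infty})dt\leq C_{0}\Big(3+\frac{D}{\Lambda}\Big)=3C_{0}+\frac{D}{16}.
\]
On the ball $B'=B_{D/2+4}(x')$ we have $\psi\geq D/8-2$. Proposition \ref{prop:davies} and (\ref{eq:force}) therefore give
\begin{equation}
\sup_{t_{1}<t\leq t'}\Vert v(t)\Vert_{L^{2}(B')}+\Vert\nabla v\Vert_{L^{2}(B'\times(t_{1},t'))}=o(1)\,e^{-D/16}.\label{eq:v}
\end{equation}

It remains to control $w$, which contains the potential flow induced by distant vorticity. Let $\varrho=(1+|x-x'|^{2}/H^{2})^{-2}$ and $W(t)=\int\varrho|u|^{2}dx$. By the inequalities of Sobolev, Calder\'on-Zygmund and H\"older,
\begin{gather*}
\Vert u\Vert_{6}^{2}+\Vert p_{0}\Vert_{3}\leq C\Theta,\qquad W\leq CH^{2}\Theta,\\
\Vert\varrho u\Vert_{3/2}\leq CH^{1/2}W^{1/2},\qquad\Vert\varrho u\Vert_{1}\leq CH^{3/2}W^{1/2}.
\end{gather*}
Since $|\nabla\varrho|\leq C\varrho/H$ and $|\Delta\varrho|\leq C\varrho/H^{2}$, the local energy inequality and (\ref{eq:press}) yield
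\begin{align*}
W' & \leq\int\big(|u|^{2}\Delta\varrho+(|u|^{2}+2p_{0})u\cdot\nabla\varrho+2\varrho(f-\nabla p_{1})\cdot u\big)dx\\
 & \leq C\Theta+C\big(H^{-1/2}\Theta+H^{3/2}g\big)W^{1/2}.
\end{align*}
Using (\ref{eq:force}), (\ref{eq:I}), (\ref{eq:t1}) and $H\leq3/\ell$, we conclude that
\begin{equation}
\sup_{t_{1}<t\leq t'}W^{1/2}\leq C\Big(H\Theta(t_{1})^{1/2}+I^{1/2}+H^{-1/2}I+H^{3/2}\int g\,dt\Big)=o(H).\label{eq:W}
\end{equation}
In particular $\Vert w\Vert_{L^{2}(B')}\leq\Vert u\Vert_{L^{2}(B')}+\Vert v\Vert_{L^{2}(B')}=o(H)$. Let $B''=B_{H/8+2}(x')$. For $x\in B''$ the ball $B_{H/4}(x)$ lies in $B'$. The interior estimate for $-\Delta w=v$ then gives, uniformly for $t_{1}<t\leq t'$,
\begin{equation}
\Vert w\Vert_{L^{\infty}(B'')}\leq CH^{-3/2}\Vert w\Vert_{L^{2}(B')}+CH^{1/2}\Vert v\Vert_{L^{2}(B')}=o(H^{-1/2}).\label{eq:w}
\end{equation}

We can now check that $\M((x',t'),1)=o(1)$. By (\ref{eq:v}), (\ref{eq:w}) and interpolation, the norm of $u$ in $L^{3}(B_{2}(x')\times(t'-1,t'))$ tends to zero. Hence so does the $L^{3/2}$-norm of the part of $p_{0}$ generated by $u\otimes u$ on $B_{2}(x')$. On $B_{1}(x')$, the gradient of the rest of $p_{0}$ is at most
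\[
C\int_{|x-x'|>2}\frac{|u|^{2}}{|x-x'|^{4}}dx\leq C\big(\Vert w\Vert_{L^{\infty}(B'')}^{2}+\Vert v\Vert_{L^{2}(B'')}^{2}+H^{-4}W\big)=o(1).
\]
The contribution of $p_{1}$ is $o(1)$ by (\ref{eq:force}).

Since $f=0$ on $B_{2}(x')$, Proposition \ref{prop:ckn} shows that $(x',t')$ is regular for large $j$, and that $|\nabla u(\cdot,t')|\leq C$ on $B_{1/2}(x')$. Comparing $u(x',t')$ with its mean over $B_{r}(x')$, where $r\leq1/2$, we get
\[
|u(x',t')|\leq Cr+\Vert w(t')\Vert_{L^{\infty}(B'')}+Cr^{-3/2}\Vert v(t')\Vert_{L^{2}(B')}.
\]
Optimizing in $r$ and using (\ref{eq:v}) and (\ref{eq:w}), we find $|u(x',t')|\leq o(1)e^{-D/40}+o(H^{-1/2})$. This is (\ref{eq:goal}), and the proof of Theorem \ref{th:main} is complete.

\subsection{Proof of Theorem \ref{th:two}}

By scaling we may take $r=1$ and $z_{0}=(0,0)$. Suppose the theorem is false for some $M$ and $\theta$. Then for each $k\geq2$ there are a solution $u_{k}$ and a time $t_{k}\in[-1/k,0]$ for which the hypotheses hold with $c=1/k$, but one of the conclusions fails. Let $u$ be a limit given by 3) of Proposition \ref{prop:ckn}, and let $\Sigma$ be its singular set at time $0$. Since $\Vert u_{k}\Vert_{L^{\infty}(Q_{1/k})}\geq k$, the origin belongs to $\Sigma$.

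By Theorem \ref{th:main}, $\omega(\cdot,0)\neq0$ almost everywhere in $B_{1}$. The field $u(\cdot,0)$ is then analytic and not identically zero on the connected set $B_{1}\setminus\Sigma$, so it too is non-zero almost everywhere. Choose a compact set $E\subset B_{1}\setminus\Sigma$ with $|B_{1}\setminus E|\leq\theta$ on which neither field vanishes. Choose also $\varphi\in C_{0}^{\infty}(B_{1}\setminus\Sigma)$ with $\Vert\varphi\Vert_{C^{2}}\leq1$ and $\int u(x,0)\cdot\varphi(x)dx>0$. Along the subsequence, $u_{k}(\cdot,t_{k})\rightarrow u(\cdot,0)$ uniformly on $E\cup\mathrm{supp}\,\varphi$, together with the first derivatives. So for large $k$, (\ref{eq:two}) holds on $E$ and (\ref{eq:weak}) holds, both with $c=1/k$. This is a contradiction.

\section{Weak solutions in critical spaces and backward uniqueness}

\subsection{Weak solutions in critical spaces}

Let $u$ be a Leray-Hopf solution on $\R^{3}\times[0,T]$, with pressure $p=(-\Delta)^{-1}\partial_{i}\partial_{l}(u_{i}u_{l})$. Then $u\in L^{3}$ and $p\in L^{3/2}$ on $\R^{3}\times(0,T)$. To apply Theorem \ref{th:two} we need a bound on $\M$. The following lemma is known (see \cite{SZ,Seregin-book}), and we give the short proof for completeness.

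\begin{lemma}\label{lem:typeI}
Suppose $u$ satisfies one of the conditions (\ref{eq:typeI}). Then $(u,p)$ is a suitable weak solution, and for every $z=(x,T)$
\[
\limsup_{r\rightarrow0}\M(z,r)\leq C(1+N^{6}).
\]
\end{lemma}

\begin{proof}
We use the refined Sobolev inequality (see \cite{BCD}, Chapter 2)
\begin{equation}
\Vert v\Vert_{4}^{2}\leq C\Vert\nabla v\Vert_{2}\Vert v\Vert_{\dot{B}_{\infty,\infty}^{-1}}.\label{eq:gmo}
\end{equation}
Under either condition $u\in L^{4}(\R^{3}\times(0,T'))$ for every $T'<T$, so (\ref{eq:lei}) holds with equality. Write $\M(r)=\M(z,r)$ and
\[
\mathcal{U}(r)=\frac{1}{r^{2}}\iint_{Q_{r}(z)}|u|^{3},\qquad\mathcal{E}(r)=\frac{1}{r}\sup_{T-r^{2}<t<T}\int_{B_{r}(x)}|u|^{2}+\frac{1}{r}\iint_{Q_{r}(z)}|\nabla u|^{2}.
\]
We claim that $\mathcal{U}(r)\leq CN^{3/2}\mathcal{E}(2r)^{3/4}$. By scaling let $r=1$. Under the first condition, integrate the inequality $\int_{B_{1}}|u|^{3}\leq C\Vert u\Vert_{\infty}^{3/2}(\int_{B_{1}}|u|^{2})^{3/4}$ in time. Under the second, apply (\ref{eq:gmo}) to $u$ times a cut-off function, which is a multiplier on $\dot{B}_{\infty,\infty}^{-1}(\R^{3})$. This gives $\iint_{Q_{1}}|u|^{4}\leq CN^{2}\mathcal{E}(2)$, and the claim follows by H\"older's inequality.

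The local energy inequality gives $\mathcal{E}(2r)\leq C(1+\M(4r))$. Splitting the pressure into a Calder\'on-Zygmund part and a harmonic part gives $\M(\lambda r)\leq C\lambda\M(r)+C\lambda^{-2}\mathcal{U}(r)$ for $\lambda\leq1/2$. Hence, for a small absolute constant $\lambda$,
\[
\M(\lambda r)\leq C\lambda\M(4r)+C\lambda^{-2}N^{3/2}(1+\M(4r))^{3/4}\leq\tfrac{1}{2}\M(4r)+C(1+N^{6}).
\]
Now iterate, and use $\M(r')\leq C(r/r')^{2}\M(r)$ for the intermediate radii $r'<r$.
\end{proof}

Suppose that $(x_{0},T)$ is singular and that (\ref{eq:typeI}) holds. By the lemma, Theorem \ref{th:two} applies at all radii $r\leq r_{0}$, for some $r_{0}>0$, with $M$ depending only on $N$. Let $\tilde{\Delta}_{j}=\Delta_{j-1}+\Delta_{j}+\Delta_{j+1}$. A field $\varphi$ as in (\ref{eq:weak}) satisfies $\Vert\tilde{\Delta}_{j}\varphi\Vert_{1}\leq C\min(1,2^{-2j})$, so that for $v\in L^{2}$
\[
\Big|\int v\cdot\varphi\Big|\leq\sum_{j}\Vert\Delta_{j}v\Vert_{\infty}\Vert\tilde{\Delta}_{j}\varphi\Vert_{1}\leq C\sum_{j}2^{-|j|}a_{j}(v).
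\]
Rescaling this inequality and using (\ref{eq:weak}) with $r=2^{-i}$, we find $c_{2}=c_{2}(N)>0$ such that
\begin{equation}
\sum_{j\in\mathbb{Z}}2^{-|j-i|}a_{j}(u(\cdot,t))\geq c_{2}\qquad\textrm{whenever }2^{-i}\leq r_{0}\textrm{ and }0\leq T-t\leq c_{2}4^{-i}.\label{eq:LP}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:crit}]
By weak continuity, a bound in $\dot{B}_{\infty,q}^{-1}$, $1\leq q\leq\infty$, which holds at almost every time holds at every time. By restricting the time interval we may assume that $t=T$. If there is a singular point at this time, then letting $i\rightarrow\infty$ in (\ref{eq:LP}) and using $a_{j}\leq N$, we get $3\limsup_{j\rightarrow\infty}a_{j}(u(\cdot,T))\geq c_{2}$. So the first assertion holds with $c(N)=c_{2}/3$, and 1) is a special case.

In the situation of 2), $a_{j}(u(\cdot,t))\rightarrow0$ for every $t$, so there is no singular point in $\R^{3}\times(0,T]$. Since $u\in L^{3}$ and $p\in L^{3/2}$, part 1) of Proposition \ref{prop:ckn} bounds $u$ for large $|x|$, uniformly on $[\delta,T]$ for each $\delta>0$. Thus $u$ is bounded on $\R^{3}\times[\delta,T]$, and a bounded Leray-Hopf solution is smooth.
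\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rate}]
We have already seen that (\ref{eq:two}) holds for $r\leq r_{0}$. For $t$ close to $T$, (\ref{eq:LP}) holds for at least $\frac{1}{2}\log\frac{1}{T-t}$ integers $i$. By Young's inequality, the $\ell^{q}$-norm in $i$ of its left-hand side is at most $3\Vert u(\cdot,t)\Vert_{\dot{B}_{\infty,q}^{-1}}$. This gives (\ref{eq:rate}) with $c(N)=c_{2}/6$.
\end{proof}

\subsection{Backward uniqueness}

We use the following linear fact, a special case of Theorem 5.1 in \cite{ESS}. Let $\omega$ be a bounded vector field on $\R^{3}\times[t_{0}-\delta,t_{0}]$, continuous together with $\partial_{t}\omega$, $\nabla\omega$ and $\nabla^{2}\omega$. If $|\partial_{t}\omega-\Delta\omega|$ is at most a constant multiple of $|\omega|+|\nabla\omega|$, and $\omega(\cdot,t_{0})=0$, then $\omega\equiv0$.

\medskip

\begin{proof}[Proof of Theorem \ref{th:bu}]
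Let $\mathcal{T}$ be the set of $t\in(0,T]$ at which $\nabla\times u(\cdot,t)=0$ in the sense of distributions. By weak continuity, $\mathcal{T}$ is closed in $(0,T]$. By Theorem \ref{th:main} there is no singular point at time $T$, and so $T\in\mathcal{T}$ by Lemma \ref{lem:an}.

Let $t_{0}\in\mathcal{T}$, $r=\sqrt{t_{0}}/2$ and $M=\sup_{x}\M((x,t_{0}),r)$. The lower bound for $\omega$ in (\ref{eq:two}) fails at time $t_{0}$ throughout every ball. Hence Theorem \ref{th:two}, with $\theta=1$, shows that $|u|\leq1/(cr)$ on $\R^{3}\times(t_{0}-c^{2}r^{2},t_{0}]$. By Lemma \ref{lem:an}, each spatial derivative of $u$ is bounded on a strip $\R^{3}\times[t_{0}-\delta,t_{0}]$ with $\delta>0$. The linear fact above, applied to (\ref{eq:vort}), gives $[t_{0}-\delta,t_{0}]\subset\mathcal{T}$.

It follows that $\mathcal{T}=(0,T]$. At each time $u(\cdot,t)$ is bounded and harmonic, and therefore constant. If $u$ and $p$ are periodic, the mean of $u$ is conserved, so $u(\cdot,T)=0$ implies $u\equiv0$.
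\end{proof}

\end{document}
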